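# Constraint satisfaction with few subpowers is in NC²

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bodirsky and Moorhead proved that every conservative Maltsev constraint satisfaction problem (CSP) is in L or is ⊕L-complete. We classify, up to constant-round logspace Turing reductions, the CSPs of all finite templates with few subpowers. This class contains all Maltsev templates and all near-unanimity templates. Each such CSP is equivalent to an explicit finite set of problems, chosen from directed non-reachability and linear equations over prime fields. In particular, each lies in DET ⊆ NC², and solutions can be found within the same bound. The L versus ⊕L dichotomy extends to all templates with a minority polymorphism, conservative or not.

## 1. Introduction

A *template* $\mathfrak B$ is a finite relational structure with finite signature. It has *few subpowers* if, for some $k\ge3$, it has a $(k+3)$-ary polymorphism $P$ satisfying
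$$P(x,x,y;\,z,y,\dots,y)=y,\qquad P(y,x,x;\,y,\dots,y,z,y,\dots,y)=y. \tag{1}$$
In the second identity, $z$ may occupy any of the positions $2,\dots,k$ after the semicolon. This condition is equivalent to having an edge polymorphism [4, 16]. It is also equivalent to the polymorphism algebra generating a congruence modular variety [2, 4]. Maltsev and near-unanimity polymorphisms are special cases.

### Previous results

- CSPs with few subpowers are in P [14], extending the Maltsev case [6]. To my knowledge no better bound was known for the whole class. Containment in NC² is raised as a possibility in [10].
- Bodirsky and Moorhead [5] proved that conservative Maltsev CSPs are in L or are ⊕L-complete.
- A recent preprint of Delic and Syed [11] states that all Maltsev CSPs are in DET, by an algorithm with $\mathrm{Mod}_n\mathrm L$ oracles. We do not use this result.
- Near-unanimity CSPs are in NL [3, 9]. They are in L if they are also congruence $n$-permutable [15].
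- Larose and Tesson [17] gave algebraic conditions for hardness for NL and $\mathrm{Mod}_p\mathrm L$.

### New results

Let $\mathrm{LIN}_p$ be solvability of linear systems over $\mathbb F_p$, and let UNREACH be directed non-reachability. An algebra with at least two elements is *$p$-affine* if it carries an $\mathbb F_p$-vector space structure for which $x-y+z$ is a term operation commuting with all operations.

Let $\mathbf A_{\mathfrak B}$ be the algebra of idempotent polymorphisms of the core of $\mathfrak B$. Write $\mathrm{HS}(\mathbf A_{\mathfrak B})$ for the class of quotients of its subalgebras. Define a finite set of problems $\Omega(\mathfrak B)$ as follows.

- It contains $\mathrm{LIN}_p$ if some algebra in $\mathrm{HS}(\mathbf A_{\mathfrak B})$ is $p$-affine.
- It contains UNREACH if some algebra in $\mathrm{HS}(\mathbf A_{\mathfrak B})$ has a compatible preorder that is not symmetric.

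A *constant-round algorithm* runs for a fixed number of rounds. Each round is a logspace transduction followed by polynomially many parallel oracle queries.

**Theorem 1.** *Let $\mathfrak B$ have few subpowers.*

1. *Each problem in $\Omega(\mathfrak B)$ has a logspace many-one reduction to $\mathrm{CSP}(\mathfrak B)$.*
2. *A constant-round algorithm with oracles $\Omega(\mathfrak B)$ decides $\mathrm{CSP}(\mathfrak B)$ and finds a solution when one exists.*

Part 1 is essentially in [17]. Part 2, the matching upper bound, is new.

**Corollary 2.** *Let $\mathfrak B$ have few subpowers.*

1. *$\mathrm{CSP}(\mathfrak B)\in\mathrm{DET}\subseteq\mathrm{NC}^2$.*
2. *If $\Omega(\mathfrak B)$ is $\emptyset$, $\{\mathrm{UNREACH}\}$ or $\{\mathrm{LIN}_p\}$, then $\mathrm{CSP}(\mathfrak B)$ is, respectively, in L, NL-complete or $\mathrm{Mod}_p\mathrm L$-complete.*
3. *If $\mathfrak B$ has a Maltsev polymorphism, then $\Omega(\mathfrak B)$ contains only problems $\mathrm{LIN}_p$.*
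4. *If $\mathfrak B$ has a minority polymorphism or a conservative Maltsev polymorphism, then $\mathrm{CSP}(\mathfrak B)$ is in L or is ⊕L-complete.*

The template is fixed throughout. We do not extend the Datalog definability result of [5].

### Method

We remove one isomorphism type of domain at a time, for all variables simultaneously. To make this induction possible, we allow constraints given by homomorphisms into algebras of bounded size.

If the domain has an abelian monolith, we tighten all constraints in parallel through maximal subalgebras. This follows an idea from parallel algorithms for permutation groups [1, 18]. If the monolith is nonabelian, we reduce satisfiability to tests on trees with boundedly many marked points. That part is inspired by [3, 9].

## 2. Algebraic tools

Fix $\mathfrak B$, and let $\mathcal V$ be the variety generated by $\mathbf A_{\mathfrak B}$. Composing $P$ with a retraction onto the core shows that $\mathcal V$ satisfies (1). Hence $\mathcal V$ is congruence modular.

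All algebras below are finite members of $\mathcal V$. They are idempotent, so singletons and congruence classes are subuniverses. An algebra is *subdirectly irreducible* if it has a least nonzero congruence, called its *monolith*. Coordinate projections are written $\pi_x$.

We use two standard facts from commutator theory [12, Chapters 4 and 5].

**(C1)** The commutator is monotone, distributes over joins, and satisfies $[\beta,\gamma]\le\beta\wedge\gamma$. For $\eta\le\beta$, the congruence $\beta/\eta$ is abelian exactly when $[\beta,\beta]\le\eta$.

**(C2)** There is a term $m$ satisfying $m(x,y,y)=x$ with the following properties for every abelian congruence $\mu$ of an algebra $A$. Each $\mu$-class carries an abelian group structure in which $m(a,b,c)=a-b+c$. Also, $m$ is a homomorphism from $\{(a,b,c):a\,\mu\,b\,\mu\,c\}$ to $A$.

Lemmas 3–6 are variants of results in [4, 12, 16]. We prove them in the form needed.

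**Lemma 3.** *Let $S\le B_0\times\dots\times B_n$ with $n+1\ge k$, and let $t\notin S$. Suppose that for each $i$, some $z^i\in S$ differs from $t$ only at coordinate $i$. Then there is a subuniverse $R\supseteq S$ omitting $t$ such that, for $a,a'\in B_0$,*
$$(a,b),\ (a',b),\ (a',b')\in R\ \Longrightarrow\ (a,b')\in R. \tag{2}$$

*Proof.* Choose $R\supseteq S$ maximal among subuniverses omitting $t=(t_0,t')$. If (2) fails, then $t=f((a,b'),\bar r)$ for some term $f$ and some tuples $\bar r$ in $R$. Apply $f(\cdot,\bar r)$ to $(a,b)$, $(a',b)$ and $(a',b')$. This gives members of $R$ of the form $(t_0,c)$, $(e,c)$ and $(e,t')$. By (1),
$$t=P\big((e,t'),(e,c),(t_0,c);\,z^0,\dots,z^{k-1}\big)\in R,$$
a contradiction. ∎

Two tuples *witness the fork* $(i,a,a')$ if they agree before coordinate $i$ and have the values $a,a'$ at $i$.

**Lemma 4.** *Let $G\subseteq V\le B_1\times\dots\times B_n$. Suppose $G$ and $V$ witness the same forks and have the same projections onto all sets of fewer than $k$ coordinates. Then $G$ generates $V$.*

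*Proof.* Let $U$ be the subuniverse generated by $G$, and suppose $t\in V\setminus U$. Take the least $i$ such that no member of $U$ agrees with $t$ on $\{1,\dots,i\}$. Take a minimal $J\subseteq\{1,\dots,i\}$ with $t_J\notin\pi_J U$. Then $i\in J$ and $|J|\ge k$.

Lemma 3 gives $R\supseteq\pi_JU$ omitting $t_J$ and satisfying (2) at coordinate $i$. Some $u\in U$ agrees with $t$ before $i$, so $G$ witnesses the fork $(i,t_i,u_i)$. Applying (2) to these witnesses and $u$ gives $t_J\in R$, a contradiction. ∎

In the next two lemmas, $A$ is subdirectly irreducible with nonabelian monolith $\mu$.

**Lemma 5.**

1. *If $\eta$ is the kernel of a homomorphism onto $A$ and $\beta\wedge\gamma\le\eta$, then $\beta\le\eta$ or $\gamma\le\eta$.*
2. *Let $S\le A\times B_1\times\dots\times B_n$ with $\pi_0S=A$. Suppose $a\,\mu\,a'$, $(a',b)\in S$ and $(a,b)\notin S$. Then $(a,b_J)\notin\pi_{\{0\}\cup J}S$ for some $J$ with $|J|<k$.*

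*Proof.* (1) Let $\eta^*$ be the unique cover of $\eta$. If neither inequality holds, then
$$[\eta^*,\eta^*]\le[\beta\vee\eta,\gamma\vee\eta]\le(\beta\wedge\gamma)\vee\eta=\eta.$$
This makes $\mu$ abelian, a contradiction.

(2) Choose $J$ minimal with $(a,b_J)\notin\pi_{\{0\}\cup J}S$, and project away the other coordinates. Suppose $|J|\ge k$. Then Lemma 3 applies to $t=(a,b)$ and gives a relation $R$. By (2),
$$\{(e,e'):\ (e,c),(e',c)\in R\text{ for some }c\}$$
is a congruence of $A$ that omits $(a,a')$. It does not contain $\mu$, so it is zero.

Thus the projection kernels of $R$ satisfy $\bigwedge_{j\in J}\eta_j\le\eta_0$. By part 1, $\eta_j\le\eta_0$ for some $j\in J$. But for $i\in J\setminus\{j\}$, the tuples $(a',b)$ and $z^i$ agree at $j$ and differ at $0$. This is a contradiction. ∎

**Lemma 6.** *Let $V\le\prod_xA_x$, and let $O$ be a set of coordinates with $\pi_xV=A_x=A$ for $x\in O$. Let $\alpha_O$ be the product congruence equal to $\mu$ on $O$ and zero elsewhere.*

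1. *Suppose $v$ is $\alpha_O$-related to a member of $V$, and $v_Y\in\pi_YV$ whenever $|Y|\le k$. Then $v\in V$.*
2. *If $V/\theta$ is subdirectly irreducible, then $\theta\ge\alpha_O|_V$, or $\theta=\ker(\pi_x|_V)$ for some $x\in O$.*

*Proof.* (1) Start with the images of $v$ and $V$ modulo $\alpha_O$, and undo the quotient by $\mu$ one coordinate at a time. By Lemma 5(2), the image of $v$ remains in the image of $V$ at each step.

(2) Write $\eta_x=\ker(\pi_x|_V)$, and suppose $\alpha_O|_V\not\le\theta$. Choose $\beta\le\alpha_O|_V$ minimal with $\beta\not\le\theta$. Choose $x\in O$ with $\beta\not\le\eta_x$.

Then $\beta\vee\eta_x$ covers $\eta_x$, so by modularity $\beta$ covers $\beta\wedge\eta_x$. Minimality of $\beta$ gives $\beta\wedge\eta_x\le\beta\wedge\theta<\beta$. Hence $\beta\wedge\theta=\beta\wedge\eta_x$, and Lemma 5(1) gives $\theta\le\eta_x$.

By modularity, $\theta\vee\beta$ covers $\theta$, so it is the unique cover of $\theta$. It is not below $\eta_x$. Therefore $\theta=\eta_x$. ∎

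The last tool uses Zhuk's strong subalgebras. We need the following consequence of [20, Theorem 3.3, Lemma 3.4 and Theorem 3.5].

**(Z)** A simple nonabelian algebra $A\in\mathcal V$ has a nonempty family $\mathcal E$ of nonempty proper subuniverses with two properties.

- The image of a member of $\mathcal E$ under a subdirect relation $S\le A^2$ belongs to $\mathcal E\cup\{A\}$.
- Let $S\le A^Y$ be subdirect and let $E_x\in\mathcal E$ for $x\in Y$. If every two of the conditions $v_x\in E_x$ can be met together in $S$, then all can.

To obtain (Z), note that $A$ has no affine quotient, and that (1) excludes nontrivial essentially unary algebras. So $A$ has a nonempty proper subuniverse of one of Zhuk's three types: binary absorbing for a fixed term, central, or PC. Choose such a type, using PC only if the central type is unavailable. Let $\mathcal E$ consist of all nonempty proper subuniverses of that type. The two properties follow from parts (2) and (3) of his Theorem 3.5.

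**Lemma 7.** *Fix a simple nonabelian $A$. From the binary projections of a subdirect $S\le A^Y$, one can compute in logspace proper subuniverses $E_x$ with $S\cap\prod_xE_x\ne\emptyset$.*

*Proof.* For $x\in Y$ and $E\in\mathcal E$, put $S(x,E)=\{v\in S:v_x\in E\}$. These sets are nonempty, and inclusions between them can be read from the binary projections.

Index the pairs $(x,E)$ by integers. Give $(x,E)$ a rank with two entries, compared lexicographically:

- the number of pairs $(y,F)$ with $S(y,F)\subseteq S(x,E)$;
- the least index of a pair defining the same set as $(x,E)$.

Strict inclusion strictly increases rank, and two pairs have equal rank exactly when they define the same set. For each $x$, choose $E_x$ of maximum rank.

Suppose $S(x,E_x)$ and $S(y,E_y)$ are disjoint. Then $F=\pi_yS(x,E_x)$ is proper, so $F\in\mathcal E$. Hence
$$\operatorname{rank}(x,E_x)\le\operatorname{rank}(y,F)\le\operatorname{rank}(y,E_y).$$
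By symmetry the ranks are equal. So the two sets are equal, a contradiction. Thus the chosen sets meet pairwise, and (Z) completes the proof. ∎

## 3. Layered instances

Let $\mathcal K\subseteq\mathrm{HS}(\mathbf A_{\mathfrak B})$ be closed under subalgebras and quotients. We identify isomorphic algebras, so $\mathcal K$ is finite.

A *layered instance of type* $(\mathcal K,s,d)$ has variables $x$ with domains $A_x\in\mathcal K$, and $s$ lists of constraints, called *layers*. Put $V_0=\prod_xA_x$. A constraint $(h,C)$ consists of a function $h:V_0\to B$, given by an oracle, and a subuniverse $C$ of $B$. Here $B\in\mathcal V$ and $|B|\le d$. Define
$$V_j=\{v\in V_{j-1}:h(v)\in C\text{ for all }(h,C)\text{ in layer }j\}.$$
We are promised that **each $h$ in layer $j$ restricts to a homomorphism on $V_{j-1}$**. Thus every $V_j$ is a subuniverse. The solutions are the members of $V_s$. Restricting domains to subalgebras preserves the promise.

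The size of an instance is its number of variables and constraints. The parameters $\mathcal K,s,d$ are constants, and "bounded" means bounded in terms of them.

Call an algorithm *fast* if it is a constant-round algorithm with oracles for $\Omega(\mathfrak B)$ and for the constraint functions. Fast algorithms are closed under composition, under polynomially many parallel runs, and under replacing an oracle by a fast algorithm. When we implement a constraint function by an algorithm, we clock the algorithm and supply a default output, so that it is defined everywhere.

**Proposition 8.** *For every $(\mathcal K,s,d)$ there is a fast algorithm computing a generating set of $V_s$.*

The generating set is empty exactly when there is no solution. So this algorithm also decides the instance and finds a solution.

We will repeatedly use one observation. The free algebra of $\mathcal V$ on boundedly many generators is finite. Hence there are only finitely many algebras of bounded size, and finitely many inequivalent terms of bounded arity. Computations with them are table look-ups. This gives:

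**(I)** Given generators of $V$ and an oracle for a homomorphism $f$ from $V$ to a bounded algebra, a fast algorithm computes $f(V)$ and a preimage of each of its elements.

Indeed, keep one generator for each value that $f$ takes on the generators, and apply all terms to this bounded list.

### The induction

We prove Proposition 8 by induction on $|\mathcal K|$, for all $s$ and $d$ at once. If all domains are singletons, evaluate the constraints on the unique assignment.

Otherwise, choose $A\in\mathcal K$ of maximum size and put $\mathcal K'=\mathcal K\setminus\{A\}$. This class is closed under subalgebras and quotients. It contains all proper subalgebras and proper quotients of $A$. Call a variable *big* if its domain is $A$.

Suppose first that $A$ is not subdirectly irreducible. Then it embeds in $A/\theta_1\times A/\theta_2$ for two nonzero congruences $\theta_1,\theta_2$. Replace each big variable by two variables with these domains. Add a new first layer requiring each such pair to lie in the image of $A$. This gives an instance over $\mathcal K'$ with an isomorphic solution set.

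We may therefore assume that $A$ has a monolith $\mu$. Section 4 treats abelian $\mu$. Sections 5 and 6 treat nonabelian $\mu$.

## 4. Abelian monolith

Choose a prime $p$ dividing the size of some $\mu$-class. By (C2), the pairs $(a,b)\in\mu$ with $p(b-a)=0$ form a nonzero congruence, which must equal $\mu$. So every $\mu$-class is an affine space over $\mathbb F_p$. A nontrivial class is a $p$-affine subalgebra of $A$, so $\mathrm{LIN}_p\in\Omega(\mathfrak B)$.

It follows that solutions and kernel bases of linear systems over $\mathbb F_p$ can be computed fast. First select, in parallel, each column outside the span of the earlier columns. Then find the unique coefficients with respect to this basis by parallel feasibility queries.

Let $\alpha$ be the product congruence equal to $\mu$ on the big variables and zero elsewhere. We also write $\alpha$ for its restriction to a subalgebra $V\le V_0$, and call the classes of this restriction the *fibres* of $V$.

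Fibres are affine spaces under $m$. Every congruence of $V$ partitions each fibre into the cosets of a subspace. Every homomorphism on $V$ restricts to an affine map from each fibre onto its image.

**Computing a fibre.** Suppose $V$ is given by a layered instance with boundedly many layers, and $u\in V/\alpha$. A fast algorithm computes an affine spanning set of the fibre over $u$. Start with the fibre of $V_0$ and process the layers in order. For each layer, evaluate its functions on the current spanning set. Its constraints then become linear equations in the coefficients of an affine combination, which we solve.

**Transport.** For $t,v,v'\in V$ with $v\,\alpha\,v'$, put $t'=m(t,v,v')$. Since $m(t,v,v)=t$ and $m(v,v,v')=v'$, we have:

**(T)** The pair $(t,t')$ lies in every congruence containing $(v,v')$. If $h$ is a homomorphism with $h(t)=h(v)$, then $h(t')=h(v')$.

**Lemma 9.** *Let $H$ generate $V/\alpha$ and have the same one-coordinate projections as $V/\alpha$. Then affine spanning sets of the fibres over $H$ together generate $V$.*

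*Proof.* The generated subalgebra $U$ contains these fibres and meets every fibre. Given $v\in V$, take $w\in U$ in the same fibre. Suppose $w_x\ne v_x$. Choose $t$ in a fibre over $H$ with $t_x\,\mu\,v_x$.

The element $t'=m(t,w,v)$ lies in the fibre of $t$, hence in $U$. So $m(w,t,t')\in U$. This element lies in the fibre of $v$. It agrees with $v$ wherever $w$ does, and also at $x$. Repeating the argument gives $v\in U$. ∎

The next lemma is the main step in this case. Let $h_i:V\to B_i$, for $1\le i\le n$, be surjective homomorphisms. Let $C_i$ be a nonempty maximal proper subuniverse of $B_i$ that is not a union of classes of any nonzero congruence. Put
$$W_i=h_i^{-1}(C_i),\qquad \nu_i=\alpha\wedge\ker h_i,\qquad \nu_{<i}=\alpha\wedge\bigwedge_{j<i}\nu_j,$$
$$\nu=\nu_{<n+1},\qquad J=\{i:\nu_{<i}\not\le\nu_i\},\qquad W_J=V\cap\bigcap_{i\in J}W_i.$$

**Lemma 10.** *The set $W_J$ meets each fibre of $V$ in exactly one $\nu$-class. The resulting map $\sigma:V/\alpha\to V/\nu$ is a homomorphism. For $W=\bigcap_iW_i$,*
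$$W/\alpha=\{u\in V/\alpha:\ h_i(\sigma(u))\in C_i\text{ for all }i\}. \tag{3}$$

*Proof.* Fix $i\in J$, so that $\nu_i\ne\alpha$. By the assumption on $C_i$, the congruence $\ker h_i$ is the largest one for which $W_i$ is a union of classes.

For $\beta\le\alpha$, let $W_i[\beta]$ be the union of the $\beta$-classes meeting $W_i$. It is a subuniverse, and by (T) it is a union of $\ker h_i$-classes. By maximality of $C_i$, it is $W_i$ or $V$. Therefore
$$\beta\le\alpha\ \text{ and }\ \beta\not\le\nu_i\quad\Longrightarrow\quad W_i[\beta]=V. \tag{4}$$
In particular, $W_i$ meets every fibre.

Let $\gamma$ consist of the pairs $(a,b)\in\alpha$ such that $m(c,a,b)\in W_i$, where $c\in W_i$ lies in the fibre $F$ of $a$. This says that $b-a$ lies in the direction space of $W_i\cap F$, so it does not depend on $c$. By (C2), $\gamma$ is a congruence.

Each $W_i\cap F$ is one $\gamma$-class, so $\gamma\le\nu_i$. Conversely, (T) gives $\nu_i\le\gamma$. Thus $W_i$ meets each fibre in exactly one $\nu_i$-class. Together with (4), this shows that $\nu_i<\beta\le\alpha$ implies $\beta=\alpha$.

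Consequently $\nu_{<i}\vee\nu_i=\alpha$. On each fibre, the subspaces corresponding to $\nu_{<i}$ and $\nu_i$ therefore sum to the whole direction space. So within a fibre, any $\nu_{<i}$-class meets any $\nu_i$-class in exactly one $\nu_{<i+1}$-class. For $i\notin J$ we have $\nu_{<i+1}=\nu_{<i}$. Induction on $i$ now proves the first assertion.

The map $\sigma$ is a homomorphism because $W_J$ is a subalgebra. Every $h_i$ factors through $V/\nu$, and $W\subseteq W_J$. These two facts give (3). ∎

Given generators of $V$ and a layered instance for $V$, we can compute $J$ fast. Indeed, $i\in J$ exactly when some $v\,\alpha\,v'$ agree under all $h_j$ with $j<i$ and differ under $h_i$. By (T), we may take $v$ from a fixed list containing one preimage of each element of $B_i$. Fact (I) supplies such a list. What remains is linear algebra in the fibre of $v$.

We can then evaluate $h_i\circ\sigma$ fast, by computing a point in the appropriate fibre of $W_J$ and applying $h_i$.

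### The algorithm

We maintain a subalgebra $V$, initially $V_0$, and two descriptions of it:

- a layered instance over $\mathcal K$ with solution set $V$;
- a layered instance with solution set $V/\alpha$, in which the big variables have domain $A/\mu$.

The second instance is over $\mathcal K'$. The induction hypothesis, fact (I) and Lemma 9 therefore provide generators of $V$.

Process the input layers in order. For the current layer, repeat the following step $d$ times, treating all its constraints $(h,C)$ in parallel.

1. Compute $h(V)$. If it is disjoint from $C$, stop: there is no solution. If it is contained in $C$, skip this constraint.
2. Otherwise choose a maximal proper subuniverse of $h(V)$ containing $C\cap h(V)$. Factor $h(V)$ by the largest congruence for which this subuniverse is a union of classes. This gives a pair $(h_i,C_i)$ as in Lemma 10.
3. Append the layer of all $(h_i,C_i)$ to the first description. Append the layer of all $(h_i\circ\sigma,C_i)$ to the second. This replaces $V$ by $W$.

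Lemma 10 shows that both descriptions remain valid layered instances with the stated solution sets. No solution of the input is lost. In each step, $h(V)$ strictly shrinks for every constraint that is not skipped. So after $d$ steps the current layer is satisfied.

After at most $sd$ steps we have $V=V_s$, together with generators. This proves the abelian case.

## 5. A criterion in terms of trees

From now on $\mu$ is nonabelian.

A *local system* on a variable set $O$ is a finite family of relations
$$R_c\le A^{X_c}\times B_c,\qquad X_c\subseteq O,\quad |X_c|\le\ell,$$
where $\ell$ and the sizes of the algebras $B_c$ are bounded. The last coordinate is called the *parameter*. The system is *full* if each $R_c$ projects onto $A$ at every $x\in X_c$.

A *tree* of the system is a finite bipartite tree with two kinds of items: *vertices*, labelled by variables, and *nodes*, labelled by indices $c$. A node labelled $c$ has one neighbour labelled $x$ for each $x\in X_c$, and no other neighbours.

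A *solution* of a tree assigns elements of $A$ to the vertices and parameters to the nodes, so that $R_c$ holds at each node labelled $c$. Items with the same label may receive different values. In a full system, any value at one vertex extends to a solution. Hence solutions of subtrees extend as well.

Put $r=\ell|A|k+2$. The system is *reflexive* if the following holds for all $x\in O$ and $a\in A$: in every tree, any set of at most $r+1$ vertices labelled $x$ can all receive the value $a$ in one solution.

Now fix $\mu$-classes $u_x$ and parameters $b_c\in B_c$ such that
$$R_c(b_c):=\{\bar a:(\bar a,b_c)\in R_c\}\subseteq\prod_{x\in X_c}u_x. \tag{5}$$
To *activate* a node labelled $c$ is to require that its parameter be $b_c$.

**Proposition 11.** *For a full reflexive system satisfying (5), the following are equivalent.*

1. *There is $v\in A^O$ with $v|_{X_c}\in R_c(b_c)$ for all $c$.*
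2. *Every tree with at most $r$ activated nodes has a solution.*

*Proof.* Clearly (1) implies (2). Assume (2). Call a tree *active* if all its nodes are activated. A *pin* prescribes the value of a vertex. Activations and pins are called *conditions*.

**Step 1. If an active tree with pins is unsatisfiable, then some set of at most $r$ of its conditions is already unsatisfiable.**

Pass to a minimal unsatisfiable subtree. If it has no node, two pins conflict. Otherwise delete one node. This leaves at most $\ell$ subtrees $T_i$, each satisfiable with its conditions. Let $y_i\in T_i$ be the neighbour of the deleted node, and let $x_i$ be its label.

Suppose the conditions of $T_i$ exclude a value $a\in u_{x_i}$ at $y_i$. We claim that fewer than $k$ of them already exclude it. If $T_i$ is a single vertex, one pin suffices. Otherwise, by (5), the conditions permit some value $a'\in u_{x_i}$ at $y_i$. Take all solutions of $T_i$ without conditions, and record the value at $y_i$ together with the values at the conditioned items. By fullness, this relation projects onto $A$ at $y_i$. Lemma 5(2) proves the claim.

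Collect these conditions for all $i$ and all excluded $a$, and add the activation of the deleted node. This gives at most $r$ conditions. In a solution satisfying them, each $y_i$ has a value in $u_{x_i}$ permitted by all the conditions of $T_i$. We could then satisfy all conditions of the tree, a contradiction.

**Step 2. Definable restrictions.**

Call $E\subseteq A$ *$x$-definable* if it is the set of possible values of a vertex labelled $x$ in some active tree with pins. Singletons and $A$ are $x$-definable. We now also allow conditions that restrict a vertex labelled $x$ to an $x$-definable set. Gluing on the defining trees shows that this produces no new definable sets.

Step 1 remains true for these conditions. Glue on the defining trees and apply Step 1. Then replace each selected condition inside a glued tree by the restriction that this tree defines. A glued tree containing no selected condition imposes nothing, by fullness.

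Call a family $(D_x)_{x\in O}$ of $x$-definable sets *good* if every active tree is satisfiable with each vertex restricted to the set for its label. By (2) and Step 1, the family $D_x=A$ is good. Choose a good family with $\sum_x|D_x|$ minimal.

If all $D_x$ are singletons, the trees with one node give (1). So suppose $|D_x|\ge2$ for some $x$. We will find a smaller good family. In the rest of the proof, trees are active and carry all the $D$-restrictions unless stated otherwise.

**Step 3. A closed family of subsets of $D_x$.**

A *pattern* is a tree with one output vertex and a list of input vertices, all labelled $x$. These vertices need not be distinct. For $E\subseteq D_x$, let $p(E)$ be the set of possible outputs of the pattern $p$ when all its inputs are restricted to $E$. Attaching a copy of $p$ by its output to every input of $q$ gives a pattern $q\circ p$ with $(q\circ p)(E)=q(p(E))$.

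Consider the nonempty proper $x$-definable subsets of $D_x$; singletons are examples. On these sets, the relation "$F=p(E)$ for some pattern $p$" is a preorder. Let $\mathcal C$ be a terminal strongly connected class. Fix $E\in\mathcal C$ and put $U=\bigcup\mathcal C$. Every member of $\mathcal C$ has the form $p(E)$, and every $p(E)$ belongs to $\mathcal C\cup\{\emptyset,D_x\}$.

We claim that *every tree is satisfiable with any set of its $x$-labelled vertices restricted to $U$.*

Use induction on the number of restricted vertices, starting from goodness. Suppose that in some solution, all but the last take values in sets $p_1(E),\dots,p_n(E)\in\mathcal C$. Attach the patterns $p_i$ at those vertices, and make the last vertex the output. The resulting pattern has a nonempty value on $E$. That value is $D_x$ or belongs to $\mathcal C$, so it meets $U$. This proves the claim.

**Step 4. Replacing $D_x$ by $E$ preserves goodness.**

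Compose patterns along a closed walk that starts at $E$ and visits all of $\mathcal C$. This gives a pattern $w$ with $w(E)=E$ and the following property: for each $a\in U$ there is a factorisation $w=q\circ p$ with $a\in p(E)$.

Let $T$ be a tree. At each of its $x$-labelled vertices attach the $(r+1)$-fold composite $w^{r+1}$, and restrict the inputs of this composite to $E$. Call the result $T'$. Since $w^{r+1}(E)=E$, it suffices to satisfy $T'$. By Step 2, it suffices to satisfy any $r$ selected conditions of $T'$.

The copies of $w$ form $r+1$ levels. Regard each condition as belonging to the piece that supplied it: the tree $T$, a copy of $w$, or the final restrictions to $E$. Some level contains no selected condition.

By Step 3, we can satisfy $T$ and all levels between $T$ and this level, with all outputs of this level lying in $U$.

Consider one copy of $w$ in this level, with output value $a\in U$. Factor it as $q\circ p$ with $a\in p(E)$. From each input of $q$ hangs a copy of $p\circ w^j$, where $j$ is the number of later levels, with its inputs restricted to $E$. Since $p(w^j(E))=p(E)$, each hanging piece has a solution with output $a$ that satisfies all its conditions.

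At most $r$ hanging pieces contain selected conditions. By reflexivity, $q$ has a solution, ignoring its own conditions, in which its output and the inputs carrying these pieces all equal $a$. Extend this solution into those pieces as just described. Extend it into the other pieces by fullness.

Doing this for every copy of $w$ in the level satisfies all selected conditions. Hence replacing $D_x$ by $E$ gives a smaller good family, a contradiction. ∎

We also need to carry out the tests in Proposition 11.

**Lemma 12.** *Fix $t$. Given a full local system and a list of $t$ labels, a fast algorithm finds all relations obtained by projecting the solution set of a tree onto $t$ items with those labels.*

*Proof.* By fullness, branches containing no marked item do not affect the projection. What remains consists of boundedly many marked or branching items, the neighbours of the nodes among them, and boundedly many connecting paths. Each path imposes a relational product of binary projections of the $R_c$. We can enumerate the bounded parts in logspace. So it suffices to find, for all $x,y\in O$, the relations imposed by paths from $x$ to $y$.

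Let $\mathcal M$ be the fixed finite monoid of subdirect subuniverses of $A^2$ under relational product. Form a digraph on $O\times\mathcal M$ with an arc
$$(y,M)\to(z,MN)$$
whenever $N=\pi_{y,z}R_c$ for distinct $y,z\in X_c$. We need reachability from $(x,\mathrm{id})$. If UNREACH belongs to $\Omega(\mathfrak B)$, use the oracle.

Otherwise, all compatible preorders on subalgebras of $A$ are symmetric. We show that the reachability problem is then in L; compare [15].

First, every idempotent $E\in\mathcal M$ is symmetric. Indeed, $E$ is transitive, and it is a preorder on the subalgebra $A_0=\{a:aEa\}$. So it is symmetric there. If $aEb$, then subdirectness and finiteness give $a_0,b_0\in A_0$ with $a_0Ea$ and $bEb_0$. Thus $a_0Eb_0$, hence $b_0Ea_0$, and so $bEa$.

Call the displayed arc *reversible* if $MNQ=M$ for some $Q\in\mathcal M$. In that case let $E$ be an idempotent power of $NQ$. Then $ME=M$, and subdirectness gives
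$$\mathrm{id}\subseteq NN^{-1}\subseteq EE^{-1}=E.$$
Therefore $MNN^{-1}=M$. The opposite arc is thus present and reversible.

Along any arc, the right ideal $M\mathcal M$ stays the same or shrinks. It shrinks strictly along an arc that is not reversible. So every walk contains at most $|\mathcal M|$ such arcs. Enumerate them, and test the intervening undirected connections in logspace by Reingold's theorem [19]. ∎

## 6. Nonabelian monolith

We finish Proposition 8 by an inner induction on $s$.

### Generators from solutions

It suffices to give a fast algorithm that finds a solution, if one exists, for every instance of type $(\mathcal K,s,d)$. Indeed, we can then build the set $G$ of Lemma 4 by parallel calls.

For a small projection, restrict the relevant domains to singletons. For a fork $(i,a,a')$, take two copies of the instance that share the variables before $i$, and fix the two copies of variable $i$ to $a$ and $a'$. Both constructions preserve the type.

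For $s=0$, finding a solution is trivial. Let $s\ge1$. By the inner induction, we can solve instances with fewer layers and compute generators of $V_0,\dots,V_{s-1}$. We may assume $V_{s-1}\ne\emptyset$.

### Describing each layer by a local system

Let $O_0$ be the set of big variables $x$ with $\pi_xV_{s-1}=A$. For each layer $j$, form the following conditions "$f(v)\in R$", where $f$ is a bounded tuple of homomorphisms on $V_{j-1}$.

- For each set $Y$ of at most $k$ variables, take $f=(\pi_y)_{y\in Y}$ and $R=\pi_YV_{j-1}$.
- For each constraint $(h,C)$ in layer $j$, list the composites of $h$ with the maps from $h(V_{j-1})$ onto its subdirectly irreducible quotients. Replace a composite by $\pi_x$ whenever the two have the same kernel and $x\in O_0$. Let $f$ be the resulting tuple. Then $\ker f=\ker h$ on $V_{j-1}$. Put $R=\{f(v):v\in V_{j-1},\ h(v)\in C\}$.

Fact (I) computes all these data. By Lemma 6(2), each entry of each $f$ is a coordinate projection or factors through $V_{j-1}/\alpha_{O_0}$.

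For any $O\subseteq O_0$, these conditions give a local system on $O$. For a condition $c=(f,R)$, let $X_c$ consist of the $x\in O$ for which $\pi_x$ is an entry of $f$. Let $g_c$ consist of the other entries of $f$, together with the maps $v\mapsto v_x/\mu$ for $x\in X_c$. Then $g_c$ is a homomorphism from $V_{j-1}/\alpha_O$ into a bounded algebra $B_c$. Rewrite $R$ in these coordinates as $R_c\le A^{X_c}\times B_c$.

By Lemma 6(1), if $v\in V_0$ has image $u\in V_{j-1}/\alpha_O$, then
$$v\in V_j\iff v|_{X_c}\in R_c(g_c(u))\text{ for every condition }c\text{ of layer }j. \tag{6}$$
Moreover, (5) holds with $b_c=g_c(u)$, and every $x\in O$ belongs to some $X_c$.

### Choosing $O$

We make two passes.

1. Remove from $O_0$ every variable at which some $R_c$, in some layer, fails to project onto $A$. Call the remaining set $O_1$. The local systems on $O_1$ are full.
2. Using Lemma 12, remove every variable at which reflexivity fails in one of the systems on $O_1$. Call the remaining set $O$.

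The systems on $O$ are full and reflexive. To see reflexivity, regard a tree on $O$ as a tree on $O_1$ in which each occurrence of a removed variable is a separate leaf. Thus no further pass is needed.

For every big $x\notin O$, the failed test supplies a proper subuniverse $Z_x$ of $A$ containing $\pi_xV_s$. It is one of the following:

- the projection $\pi_xV_{s-1}$;
- the projection of some $R_c$ at $x$;
- the set of common values available to certain $x$-labelled vertices in some tree.

In the last case, the containment holds because each member of $V_s$ induces a solution of every tree. If some $Z_x$ is empty, there is no solution.

### Deciding the instance

We construct a layered instance on $V_0/\alpha_O$. For each list $c_1,\dots,c_t$ of at most $r$ conditions of layer $j$, put the constraint
$$(g_{c_1}(u),\dots,g_{c_t}(u))\in Q_{c_1,\dots,c_t} \tag{7}$$
into the new layer $j$. Here $Q_{c_1,\dots,c_t}$ is the intersection of all projections of tree solution sets onto nodes with these labels. An empty intersection is understood as the whole product. This is a subuniverse, and Lemma 12 computes it.

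The functions in (7) are homomorphisms on $V_{j-1}/\alpha_O$. By (6) and Proposition 11, an element of $V_{j-1}/\alpha_O$ satisfies all of (7) exactly when it belongs to $V_j/\alpha_O$. Induction on $j$ shows that the new instance satisfies the promise and has solution set $V_s/\alpha_O$.

Its constraint functions can be evaluated fast. To compute $g_c(u)$, find a member of $V_{j-1}$ above $u$ and evaluate $g_c$ there. Finding that member is an instance with $j-1<s$ layers, whose domains are restricted to the classes specified by $u$.

Finally, restrict each big $x\notin O$ to $Z_x$. This does not change the solution set, and all domains now lie in $\mathcal K'$. By the outer induction, a fast algorithm finds some $u\in V_s/\alpha_O$ or reports that none exists.

We have therefore obtained a fast decision algorithm for all instances of type $(\mathcal K,s,d)$.

### Finding a solution

Suppose $V_s\ne\emptyset$. If $A$ is not simple, restrict the domains of the input to the classes specified by $u$. The result is a satisfiable instance over $\mathcal K'$.

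If $A$ is simple, use the decision algorithm, with one or two variables fixed, to compute all unary and binary projections of $V_s$. Let $Y$ be the set of big variables with projection $A$. Apply Lemma 7 to $\pi_YV_s$, and restrict each $x\in Y$ to the resulting $E_x$. Restrict every other big variable to its projection. Again the result is a satisfiable instance over $\mathcal K'$.

In both cases the outer induction finds a solution. This completes the proof of Proposition 8. ∎

## 7. Proofs of the main results

*Proof of Theorem 1.* For part 2, replace $\mathfrak B$ by its core. An ordinary instance is then a layered instance with one layer and all domains equal to $\mathbf A_{\mathfrak B}$. Its constraint functions are the projections onto the constraint scopes. Apply Proposition 8.

For part 1, we use the standard reductions in [17]: the CSP of any finite set of compatible relations of an algebra in $\mathrm{HS}(\mathbf A_{\mathfrak B})$ reduces in logspace to $\mathrm{CSP}(\mathfrak B)$.

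On a $p$-affine algebra, the relation $x+y=z$ and all singletons are compatible. They express $\mathrm{LIN}_p$, with constants encoded as multiples of a fixed nonzero vector.

Now let $\preceq$ be a compatible preorder with $a\preceq b$ and $b\not\preceq a$. Given a digraph, impose $x\preceq y$ for each arc $x\to y$. Fix the source to $b$ and the target to $a$. This instance is satisfiable exactly when the target is unreachable from the source. ∎

*Proof of Corollary 2.* (1) The classes L, NL and $\mathrm{Mod}_p\mathrm L$ are contained in DET. The class DET is closed under NC¹ Turing reductions and is contained in NC² [7, 8]. Hence it contains every problem decided by a constant-round algorithm with these oracles.

(2) Without oracles, a constant-round algorithm runs in logspace. With only UNREACH, induction on the rounds puts every output bit in NL, because NL is closed under complement. With only $\mathrm{LIN}_p$, the same induction works because $\mathrm{Mod}_p\mathrm L^{\mathrm{Mod}_p\mathrm L}=\mathrm{Mod}_p\mathrm L$ for prime $p$ [13]. Hardness follows from Theorem 1(1), since UNREACH is NL-complete and $\mathrm{LIN}_p$ is $\mathrm{Mod}_p\mathrm L$-complete [7].

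(3) The core inherits a Maltsev polymorphism. Applying it to the pairs $(a,a),(a,b),(b,b)$ gives $(b,a)$. So every compatible preorder is symmetric.

(4) Either kind of operation passes to the core and to every member of $\mathrm{HS}(\mathbf A_{\mathfrak B})$. On a $p$-affine algebra, term operations are affine maps, so the only Maltsev term operation is $x-y+z$. If this operation is a minority or is conservative, then $x-y+x=y$ for all $x,y$. This forces $p=2$. Hence $\Omega(\mathfrak B)\subseteq\{\mathrm{LIN}_2\}$, and part 2 applies. ∎
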